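\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}

\begin{document}

\title[Malmquist--Takenaka series]{Malmquist--Takenaka series:\\ everywhere divergence and growth of partial sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Carleson's theorem fails for Malmquist--Takenaka series, even for continuous functions: there are a complete system and a function in the disc algebra whose expansion diverges at every point of the circle. We also find the exact size of this failure. In any system, the partial sums of a bounded function are $O((\log\log n)^2)$ almost everywhere, and no smaller order is valid. A modulus of continuity $O((\log\log\frac1\delta)^{-\alpha})$ guarantees almost everywhere convergence in all complete systems if and only if $\alpha>2$.
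\end{abstract}

\subjclass[2020]{42C10, 42A20, 30J10, 30H10.}
\keywords{Malmquist--Takenaka systems, Blaschke products, almost everywhere convergence, disc algebra.}

\maketitle

\section{Introduction}

Let $\D$ be the unit disc, $\T$ its boundary and $m$ the normalized arc length on $\T$. We write $\|\cdot\|_p$ for the norm of $L^p=L^p(\T,m)$, $H^p$ for the Hardy spaces, $A(\D)$ for the disc algebra, and $P$ for the orthogonal projection of $L^2$ onto $H^2$. The modulus of continuity of $f$ on $\T$ is $\omega_f$. For $a\in\D$ we put $b_a(z)=(z-a)/(1-\bar az)$. A sequence $(a_n)_{n\ge0}$ in $\D$ generates the \emph{Malmquist--Takenaka system} (MT system for short)
$$\phi_n(z)=\frac{\sqrt{1-|a_n|^2}}{1-\bar a_nz}\,B_n(z),\qquad B_n=\prod_{k<n}b_{a_k},$$
and the partial sums $S_nf=\sum_{k<n}\langle f,\phi_k\rangle\phi_k$.

These systems date from 1925 \cite{T}. They are orthonormal, and they are complete in $H^2$ exactly when $\sum(1-|a_n|)=+\infty$. In that case $S_nf\to f$ in norm for every $f\in H^p$, $1<p<+\infty$; see \cite{CP}, which also describes their role in phase unwinding and adaptive Fourier decomposition. When all the $a_n$ vanish we have the Taylor series, and Carleson's theorem \cite{C} says that $S_nf\to f$ almost everywhere for $f\in H^2$.

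The problem of extending Carleson's theorem to MT systems was taken up by Mnatsakanyan. He obtained almost everywhere convergence when the $a_n$ stay in a compact set or in a non-tangential triangle \cite{M1}, and for a system of wavelet type \cite{M2}. He also showed in \cite{M1} that, for points equally spaced on a circle of radius $r$ with logarithmically enlarged gaps, the $L^2$ norm of the maximal partial sum operator can be of order $(\log\frac1{1-r})^{1/2}$. So there is no $L^2$ maximal inequality valid for all systems. Since the $S_n$ do not commute with rotations, this does not by itself produce a divergent series, and it says nothing about bounded or continuous functions. We know of no earlier example of divergence on a set of positive measure, even in $H^2$.

Here we answer the general question in the negative, and we determine what remains true. For \emph{every} MT system and every $f\in L^\infty$ we prove that
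$$\limsup_{n\to+\infty}\frac{|S_nf(x)|}{(\log\log n)^2}\le C\|f\|_\infty\qquad\text{for almost every }x\in\T,$$
where $C$ is absolute, and that the limit is $0$ when $f\in A(\D)$ (Th.~\ref{thm growth}). Conversely, for any positive sequence $u_n=o((\log\log n)^2)$, there are a complete MT system and $f\in A(\D)$ such that
$$\limsup_{n\to+\infty}\frac{|S_nf(x)|}{u_n}=+\infty\qquad\text{for every }x\in\T$$
(Th.~\ref{thm div}). The square has a simple origin. One factor $\log\log n$ comes from the unboundedness of $P$ on $L^\infty$. The other comes from a martingale transform, which is realized by a Blaschke product with zeros along an arc.

Section 2 contains the notation and four elementary lemmas. In section 3 we prove the upper bound by a stopping time argument along a random walk in $\D$, and we deduce a test for almost everywhere convergence (Th.~\ref{thm test}). Section 4 is devoted to the lower bound. We conclude with examples which show that the critical modulus of continuity is $(\log\log\frac1\delta)^{-2}$ (Cor.~\ref{cor alpha}), and that everywhere divergence is possible however slowly the $a_n$ are allowed to approach $\T$.

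We write $X\lesssim Y$, or $X=O(Y)$, when $|X|\le CY$. Inside the proofs these constants are absolute; in particular they never depend on $(a_n)$. The inequalities of Bernstein, Jackson and M.~Riesz that we use can be found in \cite{Z}.

\section{Preliminary results}

Fix a sequence $(a_n)$. For $f\in L^2$ we put $f_n=P(\ov{B_n}f)$, seen as a holomorphic function on $\D$. If $\theta$ is a finite Blaschke product, the orthogonal projection of $L^2$ onto $H^2\ominus\theta H^2$ is $\Pi_\theta f=Pf-\theta P(\bar\theta f)$. Since $S_n=\Pi_{B_n}$, we have
\begin{equation}\label{eq Sn}
S_nf=f_0-B_nf_n,\qquad\langle f,\phi_n\rangle=\sqrt{1-|a_n|^2}\,f_n(a_n),
\end{equation}
and, for $l\le n$,
\begin{equation}\label{eq block}
S_nf-S_lf=B_l\,\Pi_{B_n/B_l}f_l.
\end{equation}
We denote by $m_z$ the harmonic measure on $\T$ at $z\in\D$.

\begin{defin}
For $z\in\D$, $k\ge0$ and a set $E$ of indices, let
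$$\nu_z(k)=1-|b_{a_k}(z)|^2,\qquad\nu_z(E)=\sum_{k\in E}\nu_z(k).$$
A \emph{window} is a finite interval of indices $W=\{l,\dots,n\}$. We put $W^\circ=W\setminus\{n\}$ and call $\nu_z(W^\circ)$ the \emph{mass} of $W$ at $z$. A singleton has mass $0$.
\end{defin}

If $\{l,\dots,n\}$ has mass $s$ at $z$, then
\begin{equation}\label{eq mass}
1-s\le\big|(B_n/B_l)(z)\big|^2\le e^{-s}.
\end{equation}

\begin{rem}\label{rem mobius}
Let $\varphi=b_z^{-1}$. It maps $m$ to $m_z$, and $b_a\circ\varphi$ is a unimodular multiple of $b_{b_z(a)}$. Moreover $P(F\circ\varphi)-(PF)\circ\varphi$ is constant for every $F\in L^2$, because $F-PF$ is antiholomorphic. Hence a statement about $m_z$, $\nu_z$ and differences of values of Riesz projections need only be proved for $z=0$.
\end{rem}

\begin{lem}\label{lem step}
Let $z,w\in\D$ with $|b_z(w)|=\frac12$. There is a function $u$ on $\T$ such that $|u|\le1$ and
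$$PF(w)-PF(z)=\int Fu\,dm_z\qquad\text{for all }F\in L^2.$$
\end{lem}
\begin{proof}
For $z=0$, take $u(\zeta)=w\bar\zeta/(1-w\bar\zeta)$.
\end{proof}

For bounded functions, Bessel's inequality improves on windows of small mass.

\begin{lem}\label{lem bessel}
Let $\|f\|_\infty\le1$ and $0<\eps\le\frac12$. If the window $W$ has mass at most $\eps$ at $z$, then
$$\sum_{k\in W^\circ}\nu_z(k)\,|f_k(a_k)-f_k(z)|^2\lesssim\eps\log^2\frac1\eps.$$
\end{lem}
\begin{proof}
We may assume that $z=0$. Replacing $f$ by $\ov{B_l}f$, where $l=\min W$, and discarding $a_0,\dots,a_{l-1}$, we may also assume that $W=\{0,\dots,n\}$. Since $|f_k(0)|\le1$, it is enough to bound $\sum_{k<n}\nu_0(k)|f_k(a_k)|^2$, which equals $\|S_nf\|_2^2$ by \eqref{eq Sn}.

Let $\theta$ be the unimodular multiple of $B_n$ with $\theta(0)>0$. By \eqref{eq mass} we have $\|1-\theta\|_2^2=2-2\theta(0)\le2\eps$. Write
$$S_nf=(1-\theta)Pf+\theta P\big((1-\bar\theta)f\big).$$
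The second term has $L^2$ norm at most $\sqrt{2\eps}$. For the first, let $p=2+\log\frac1\eps$ and $\frac1s=\frac12-\frac1p$. The theorem of M.~Riesz gives $\|Pf\|_p\lesssim p$. Since $|1-\theta|\le2$, we have $\|1-\theta\|_s\le2\eps^{1/s}\le2e\sqrt\eps$. H\"older's inequality ends the proof.
\end{proof}

The next lemma is Schur's test for a Gram matrix with geometric decay. The same estimate by row sums, explicit in the ratio, is used for lacunary monomials in \cite[Lemma 3.1 and Prop.~3.2]{GL}.

\begin{lem}\label{lem schur}
Let $\|g\|_\infty\le1$, $z\in\D$ and $\tau,\eta\in(0,1)$. Let $H$ be a finite set of indices such that $|\int g\ov{B_k}\,dm_z|>\eta$ for all $k\in H$. Then $H$ is covered by at most $5\tau^{-1}\eta^{-2}$ windows of mass at most $\tau$ at $z$.
\end{lem}
\begin{proof}
Let $k_s$ be the first element of $H$ which is not in $W_1\cup\dots\cup W_{s-1}$, and let $W_s\subset\{0,\dots,\max H\}$ be the longest window of mass at most $\tau$ starting at $k_s$. The window $\{k_s,\dots,k_{s+1}\}$ has mass larger than $\tau$, so \eqref{eq mass} gives
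$$\Big|\int B_{k_t}\ov{B_{k_s}}\,dm_z\Big|\le e^{-\tau|t-s|/2}.$$
The Gram matrix of the $B_{k_s}$ in $L^2(m_z)$ therefore has norm at most $1+2/(e^{\tau/2}-1)\le5/\tau$. Thus $\sum_s|\int g\ov{B_{k_s}}\,dm_z|^2\le5/\tau$, and each term exceeds $\eta^2$.
\end{proof}

The last lemma will be needed only in section 4.

\begin{lem}\label{lem toeplitz}
Let $d\ge2$ be an integer, $r=1-\frac1d$, $x\in\T$ and $F\in H^\infty$. Let $g$ be a polynomial of degree at most $3d$ with $\|g\|_\infty\le1$.
\begin{enumerate}[(i)]
\item We have $|P(\bar Fg)(x)|\lesssim d^{1/2}\,\|F(r\,\cdot)\|_2$.
\item If the spectrum of $g$ lies in $[d,3d]$, then
$$\big|P(\bar Fg)(x)-\ov{F(rx)}\,g(x)\big|\lesssim d^{-1/2}\,\|F'(r\,\cdot)\|_2.$$
\end{enumerate}
\end{lem}
\begin{proof}
Put $t_l=\sum_{n\ge l}\hat g(n)x^n$, so that $t_l=0$ for $l>3d$ and
$$P(\bar Fg)(x)=\sum_{l\ge0}\ov{\hat F(l)x^l}\;t_l.$$
Parseval's identity and Bernstein's inequality give
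$$\sum_{l\ge1}|t_l|^2=\int\Big|\frac{g(\zeta)-g(x)}{\zeta-x}\Big|^2dm(\zeta)\le\int\min\Big(3d,\frac2{|\zeta-x|}\Big)^2dm(\zeta)\lesssim d.$$
As $|t_0|\le1$ and $r^{-l}\le64$ for $l\le3d$, assertion (i) follows from the Cauchy--Schwarz inequality.

In (ii), the difference equals $\sum_{l\ge1}\ov{\hat F(l)x^l}\,(t_l-r^lg(x))$. By Cauchy--Schwarz again, it suffices to check that
$$\sum_{l\ge1}\frac{|t_l-r^lg(x)|^2}{l^2r^{2l}}\lesssim\frac1d.$$
For $l\le d$ we have $t_l=g(x)$ and $1-r^l\le l/d$, so each term is $O(d^{-2})$. The sum of the other terms is $\lesssim d^{-2}\sum_l|t_l|^2+\sum_{l>d}l^{-2}\lesssim1/d$.
\end{proof}

\section{Growth of the partial sums}

In this section the sequence $(a_n)$ is arbitrary. The main step is an estimate inside the disc which is uniform in $n$.

\begin{prop}\label{prop interior}
Let $\|f\|_\infty\le1$ and $U=\sup_{n\ge0}|f_n|$. There is an absolute constant $C$ such that, for $d\ge16$ and $r=1-\frac1d$,
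$$\int\big(U(r\zeta)-C(\log\log d)^2\big)_+\,dm(\zeta)\lesssim\frac1{\log d}\,.$$
\end{prop}

For the Taylor series, a bound of this kind follows from an idea of Carleson \cite{C}: one discards the small local Fourier coefficients, and only a few frequencies remain at each scale. We shall do the same by means of Lemma~\ref{lem schur}. The new difficulty is that a window of small mass at one point can have a large mass closer to $\T$, so that it has to be split again and again.

\subsection{A random walk}

Let $\xi_1,\xi_2,\dots$ be independent random variables with law $m$, and let $\mathcal F_j=\sigma(\xi_1,\dots,\xi_j)$. The \emph{walk starting at} $z\in\D$ is the Markov chain
$$Z_0=z,\qquad Z_{j+1}=b_{Z_j}^{-1}(\xi_{j+1}/2).$$
Lemma~\ref{lem step} applies to two consecutive positions, in either order. In particular,
\begin{equation}\label{eq onestep}
|f_k(Z_{j+1})-f_k(Z_j)|\le\|f\|_\infty.
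\end{equation}

\begin{lem}\label{lem walk}
Let $\|f\|_\infty\le1$, $k\ge0$ and $0\le j\le L$.
\begin{enumerate}[(i)]
\item The sequence $(\nu_{Z_i}(k))_i$ is a positive supermartingale.
\item For $t>0$, we have $\PP\big(\max_{j\le i\le L}|f_k(Z_i)-f_k(Z_j)|>t\,\big|\,\mathcal F_j\big)\le t^{-2}$.
\item If $Z_0=0$, the law of $Z_L$ is rotation invariant and $\E(1-|Z_L|^2)^{1/2}\le\kappa^L$, where $\kappa<1$ is absolute.
\end{enumerate}
\end{lem}
\begin{proof}
By the mean value property, harmonic functions of the walk are martingales and superharmonic functions are supermartingales. This gives (i).

For fixed $z$, the function $w\mapsto\int|f_k-f_k(z)|^2dm_w$ is a harmonic majorant of $|f_k(w)-f_k(z)|^2$. Its value at $z$ is at most $1$ by Remark~\ref{rem mobius}. Hence $\E(|f_k(Z_L)-f_k(Z_j)|^2\,|\,\mathcal F_j)\le1$, and (ii) is Doob's inequality.

In (iii), rotating all the $\xi_i$ rotates the walk. Moreover
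$$1-|Z_{i+1}|^2=\frac34\cdot\frac{1-|Z_i|^2}{|1+\bar Z_i\xi_{i+1}/2|^2}\,.$$
Since integral means increase with the radius, we can take $\kappa=\frac{\sqrt3}2\int|1+\zeta/2|^{-1}dm(\zeta)$. The Cauchy--Schwarz inequality, which is strict here, gives $\kappa<1$.
\end{proof}

We first treat a single window. The proof follows the scheme of the John--Nirenberg inequality \cite{JN}, on a random tree of windows.

\begin{lem}\label{lem window}
There is an absolute constant $C_0\ge2$ with the following property. Let $\|f\|_\infty\le1$, let $L\ge10$ and $q\ge1$ be integers, and let $W_0$ be a window of mass at most $L^{-6}$ at $z$. Then the walk starting at $z$ satisfies
$$\PP\Big(\max_{k\in W_0}\ \max_{j\le L}|f_k(Z_j)-f_k(z)|>2C_0\,q\log L\Big)\le2L^2\,3^{-q}.$$
\end{lem}
\begin{proof}
We put $\tau=L^{-6}$, $\lambda=C_0\log L\ge4$ and $X_k(w)=|f_k(w)-f_k(z)|$.

\smallskip
\emph{Step 1: the tree.} We define random partitions $\mathcal W_0,\dots,\mathcal W_L$ of $W_0$ into windows. Let $\mathcal W_0=\{W_0\}$. To get $\mathcal W_i$, we cut each $W\in\mathcal W_{i-1}$, from left to right, into windows of maximal length whose mass at $Z_i$ is at most $\tau$. Every piece $W'$ except the last one satisfies $W'\subset W^\circ$ and $\nu_{Z_i}(W')>\tau$. Consequently, if $W\in\mathcal W_j$ and $i>j$,
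\begin{equation}\label{eq cuts}
\#\{\text{new left endpoints appearing in $W$ at time $i$}\}\le\nu_{Z_i}(W^\circ)/\tau.
\end{equation}

A \emph{node} is a pair $(j,W)$ with $W\in\mathcal W_j$. Its descendants are the nodes $(i,W')$ with $i>j$ and $W'\subset W$. Its \emph{value} and its \emph{weight} are
$$V(j,W)=X_{\min W}(Z_j),\qquad\mu(j,W)=\nu_{Z_j}(W^\circ)+L^{-8}.$$
We claim that
\begin{equation}\label{eq close}
|X_k(Z_j)-V(j,W)|\le1\qquad\text{for all }k\in W.
\end{equation}
Let $l=\min W$ and $\theta=B_k/B_l$. The mass of $W$ is at most $\tau$ at each of $Z_0,\dots,Z_j$. So for $i\le j$,
$$\|\theta-\theta(Z_i)\|_{L^2(m_{Z_i})}^2=1-|\theta(Z_i)|^2\le\tau,$$
and Lemma~\ref{lem step} gives $|\theta(Z_{i+1})-\theta(Z_i)|\le\sqrt\tau$. Choose $\beta\in\T$ with $|\beta-\theta(z)|\le\tau$. Then $\|\theta-\beta\|_{L^2(m_{Z_i})}\le(i+2)\sqrt\tau$. We apply Lemma~\ref{lem step} at each step to
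$$f_l-\beta f_k=P\big(f\,\ov{B_k}\,(\theta-\beta)\big).$$
The values of this function at $z$ and at $Z_j$ differ by at most $L(L+1)\sqrt\tau\le1$, which proves \eqref{eq close}.

By \eqref{eq onestep} and \eqref{eq close}, the values of a node and of its parent differ by at most $2$. Also, \eqref{eq close} gives $|X_k(a_k)-V(j,W)|\le|f_k(a_k)-f_k(Z_j)|+1$ for $k\in W$. We apply Lemma~\ref{lem bessel} at the point $Z_j$ with $\eps=\mu(j,W)\in[L^{-8},2L^{-6}]$. By Chebyshev's inequality, if $C_0$ is large enough, every node satisfies
\begin{equation}\label{eq bmo}
\nu_{Z_j}\big(\{k\in W^\circ:\ |X_k(a_k)-V(j,W)|\ge\lambda/2\}\big)\le\tfrac1{10}\,\mu(j,W).
\end{equation}
This fixes $C_0$. Note that the numbers $X_k(a_k)$ are not random.

\smallskip
\emph{Step 2: one generation.} Given a node $(j,W)$, let $\mathcal S=\mathcal S(j,W)$ be the set of its descendants whose value exceeds $V(j,W)+\lambda$ and which are the first to do so on their branch. Their windows are disjoint. Writing $\mu=\mu(j,W)$, we shall prove that
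\begin{equation}\label{eq third}
\E\Big(\sum_{(i,W')\in\mathcal S}\mu(i,W')\ \Big|\ \mathcal F_j\Big)\le\frac\mu3\,.
\end{equation}
Let $E=\{k\in W^\circ:X_k(a_k)\ge V(j,W)+\lambda/2\}$. This set is $\mathcal F_j$-measurable, and $\nu_{Z_j}(E)\le\mu/10$ by \eqref{eq bmo}. If $(i,W')\in\mathcal S$ and $k\in(W')^\circ\setminus E$, then $X_k(a_k)<V(i,W')-\lambda/2$. So \eqref{eq bmo}, applied this time to $(i,W')$, yields
\begin{equation}\label{eq nine}
\tfrac9{10}\,\mu(i,W')\le\nu_{Z_i}(E\cap W')+L^{-8}.
\end{equation}

We sum \eqref{eq nine} over $\mathcal S$. For $k\in E$, let $T_k$ be the time of the node of $\mathcal S$ containing $k$, and $T_k=L$ if there is no such node. This is a stopping time. By Lemma~\ref{lem walk}(i), the first terms on the right of \eqref{eq nine} contribute to the conditional expectation at most
$$\sum_{k\in E}\E\big(\nu_{Z_{T_k}}(k)\,\big|\,\mathcal F_j\big)\le\nu_{Z_j}(E)\le\frac\mu{10}\,.$$
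To handle the second terms, we count the nodes of $\mathcal S$ by their left endpoints. The endpoint $l=\min W$ occurs only if $|f_l(Z_i)-f_l(Z_j)|>\lambda$ for some $i\in(j,L]$. By Lemma~\ref{lem walk}(ii), this has conditional probability at most $\lambda^{-2}\le\frac1{10}$. All the other endpoints appear after time $j$. By \eqref{eq cuts} and Lemma~\ref{lem walk}(i), their conditional expected number is at most $L\mu/\tau=L^7\mu$. Hence
$$L^{-8}\,\E(\#\mathcal S\,|\,\mathcal F_j)\le\frac{L^{-8}}{10}+\frac\mu L\le\frac{2\mu}{10}\,.$$
Since $\frac{10}9\cdot\frac3{10}=\frac13$, we obtain \eqref{eq third}.

\smallskip
\emph{Step 3: iteration.} Let $\mathcal G_0=\{(0,W_0)\}$, and let $\mathcal G_{s+1}$ be the union of the sets $\mathcal S(j,W)$ for $(j,W)\in\mathcal G_s$. There are finitely many possible pairs $(j,W)$, and the event $\{(j,W)\in\mathcal G_s\}$ belongs to $\mathcal F_j$. So \eqref{eq third} shows that the expected total weight of $\mathcal G_q$ is at most $2\tau3^{-q}$. Every node has weight at least $L^{-8}$, whence
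$$\PP(\mathcal G_q\ne\emptyset)\le2L^23^{-q}.$$
The root has value $0$, so the nodes of $\mathcal G_s$ have value at most $s(\lambda+2)$. By induction on $s$, a branch which reaches a value larger than $q(\lambda+2)$ must therefore meet each of $\mathcal G_1,\dots,\mathcal G_q$. As $2q\lambda\ge q(\lambda+2)+1$, the lemma follows from \eqref{eq close}.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop interior}]
Let $L$ be the least integer such that $L\ge10$ and $\kappa^L\sqrt d\le\frac12$. It is comparable to $\log d$. We put $q=\lceil13\log L\rceil$ and $t=3+2C_0q\log L$, so that $t\lesssim(\log\log d)^2$. We start the walk at $0$.

Fix $n$. For $1\le j\le L$ let
$$H_j=\{k\le n:\ |f_k(Z_j)-f_k(Z_{j-1})|>1/L\}.$$
By Lemma~\ref{lem step} and Lemma~\ref{lem schur}, both applied at $z=Z_j$, the set $H_j$ is covered by at most $5L^8$ windows of mass at most $L^{-6}$ at $Z_j$. These windows are $\mathcal F_j$-measurable. We apply Lemma~\ref{lem window} to each of them, using the Markov property. Outside an event of probability at most
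$$L\cdot5L^8\cdot2L^23^{-q}\le10L^{-2},$$
we get $|f_k(Z_L)-f_k(Z_j)|\le t-3$ for all $j\le L$ and all $k\in H_j$.

If $k\le n$ belongs to no $H_j$, then $|f_k(Z_L)|\le|f_k(0)|+1\le2$. Otherwise, the first $j$ with $k\in H_j$ satisfies $|f_k(Z_j)|\le3$ by \eqref{eq onestep}. Thus $\max_{k\le n}|f_k(Z_L)|\le t$ outside the event above. Letting $n\to+\infty$, we get $\PP(U(Z_L)>t)\le10L^{-2}$. Since $U(Z_L)\le L+1$ in any case,
$$\E\big(U(Z_L)-t\big)_+\le10/L.$$

The $f_n$ are bounded in $H^2$, so $(U-t)_+$ is continuous and subharmonic. Its mean $I(\rho)$ on the circle of radius $\rho$ is therefore nondecreasing. By Lemma~\ref{lem walk}(iii), we have $\E\,I(|Z_L|)\le10/L$ and $\PP(|Z_L|<r)\le\kappa^L\sqrt d\le\frac12$. Hence $I(r)\le20/L$.
\end{proof}

\subsection{Estimates on the circle}

\begin{thm}\label{thm growth}
There is an absolute constant $C$ such that, for every MT system and every $f\in L^\infty$:
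\begin{enumerate}[(i)]
\item $\displaystyle\int\max_{n\le N}|S_nf|\,dm\le C(\log\log N)^2\|f\|_\infty$ for $N\ge16$;
\item $\displaystyle\limsup_{n\to+\infty}\frac{|S_nf|}{(\log\log n)^2}\le C\|f\|_\infty$ almost everywhere;
\item if $f\in A(\D)$, then $S_nf=o((\log\log n)^2)$ almost everywhere.
\end{enumerate}
\end{thm}
\begin{proof}
Assume that $\|f\|_\infty\le1$. Let $S^*_N=\max_{n\le N}|S_nf|$ and $r=1-N^{-11}$. The set $E$ of points of $\T$ within distance $N^{-3}$ of $\{a_0,\dots,a_{N-1}\}$ has measure $O(N^{-2})$. Since $(S_N^*)^2\le\sum_{k<N}|\phi_k|^2$, we have
$$\int_ES_N^*\,dm\le(Nm(E))^{1/2}\lesssim N^{-1/2}.$$
If $\zeta\in\T\setminus E$ and $z\in[r\zeta,\zeta]$, then $|1-\bar a_kz|\ge N^{-3}/2$ for all $k<N$. It follows that $|\phi_k'(z)|\le12N^{10}$ for $k<N$. With \eqref{eq Sn}, this gives for $n\le N$
$$|S_nf(\zeta)|\le|S_nf(r\zeta)|+12\le2U(r\zeta)+12.$$
By Prop.~\ref{prop interior}, there is an absolute constant $C'$ such that
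$$\int\big(S_N^*-C'(\log\log N)^2\big)_+\,dm\lesssim\frac1{\log N}\,.$$
This proves (i). The right-hand side is summable along $N=2^{2^j}$, so the integrands tend to $0$ almost everywhere along this sequence, and (ii) follows.

If $g$ is a polynomial, then $P(\ov{B_n}g)$ is a polynomial of no larger degree and no larger $L^2$ norm. So the $S_ng$ are uniformly bounded, by \eqref{eq Sn}. We get (iii) by applying (ii) to $f-g$ with $\|f-g\|_\infty$ small.
\end{proof}

\begin{thm}\label{thm test}
Let $f\in A(\D)$ satisfy
\begin{equation}\label{eq dini}
\int_1^{+\infty}t\;\omega_f\big(e^{-e^t}\big)\,dt<+\infty.
\end{equation}
Then $S_nf\to f$ almost everywhere, for every complete MT system.
\end{thm}
\begin{proof}
Let $d\ge16$, $r=1-\frac1d$, and let $g$ be a polynomial of degree at most $d$ with $\|g\|_\infty\le1$. The polynomial $v=P(\ov{B_n}g)$ has degree at most $d$, and Cauchy's formula gives $|v'(z)|\le(1-|z|^2)^{-1}$. Hence $\|v'\|_\infty\le r^{-d}\|v'(r\,\cdot)\|_\infty\le4d$, so that $|v(\zeta)-v(r\zeta)|\le4$ on $\T$. From \eqref{eq Sn} and Prop.~\ref{prop interior} we deduce, for all polynomials $g$ of degree at most $d$,
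\begin{equation}\label{eq poly}
\int\sup_{n\ge0}|S_ng|\,dm\lesssim(\log\log d)^2\|g\|_\infty.
\end{equation}
Moreover $S_ng\to g$ uniformly. Indeed $P(\ov{B_n}g)\to0$ in $H^2$ by completeness, and these functions lie in a fixed finite dimensional space.

Let $d_j=\lceil\exp\exp2^j\rceil$. By Jackson's theorem, $f$ is the sum of a uniformly convergent series $\sum_{j\ge0}g^{(j)}$ of polynomials such that $\deg g^{(j)}\le d_j$ and $\|g^{(j+1)}\|_\infty\lesssim\omega_f(1/d_j)$. Condition \eqref{eq dini} implies $\sum_j4^j\omega_f(1/d_j)<+\infty$. So by \eqref{eq poly}, the series $\sum_j\sup_n|S_ng^{(j)}(x)|$ converges for almost every $x$. At such a point we may let $n\to+\infty$ term by term in $S_nf(x)=\sum_jS_ng^{(j)}(x)$.
\end{proof}

\section{Everywhere divergence}

We now show that the bound in Th.~\ref{thm growth}(i) is attained, and even at all points of $\T$ simultaneously.

\begin{prop}\label{prop finite}
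There is $c_0>0$ with the following property. For every large integer $N$, there are points $a_0=0,a_1,\dots,a_{N-1}$ in $\D$ and a polynomial $G$ of degree less than $N$ such that $\|G\|_\infty\le1$, $S_NG=G$ and
$$\max_{n\le N}|S_nG(x)|\ge c_0(\log\log N)^2\qquad\text{for every }x\in\T.$$
\end{prop}

Let $\Sigma$ be a fixed finite subset of the disc $\{|s|\le\frac12\}$ such that every point of this disc is within $\frac1{16}$ of $\Sigma$. All the parameters are determined by one large integer $K$:
\begin{equation}\label{eq param}
Q=2\,(\#\Sigma)^K,\qquad D=2^{Q^3},\qquad\eps=\frac{\pi^2}{\log D},\qquad d=D^K,\qquad M=d^3.
\end{equation}

\subsection{A family of polynomials}

For $s=(s_1,\dots,s_K)\in\Sigma^K$ we define functions on $\T$ by the following recursion, which is a truncated form of the Schur algorithm:
$$h_0^s=0,\qquad\Delta_j^s(\zeta)=s_j\big(1-|h^s_{j-1}(\zeta)|^2\big)\zeta^{2D^j},\qquad h_j^s=h_{j-1}^s+\Delta_j^s.$$
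We put $h^s=h_K^s=\sum_{j=1}^K\Delta_j^s$.

\begin{lem}\label{lem h}
Each $\Delta_j^s$ is a polynomial with spectrum in $[D^j,3D^j]$, and we have $\|\Delta_j^s\|_\infty\le\frac12$ and $\|h^s\|_\infty\le1$. For every $x\in\T$ there is $s\in\Sigma^K$ such that
\begin{equation}\label{eq good}
\Big|\sum_{j=1}^K(-1)^j\Delta_j^s(x)\Big|\ge\frac K{16}\,.
\end{equation}
\end{lem}
\begin{proof}
The bounds follow by induction, since $t+\frac12(1-t^2)\le1$ on $[0,1]$. If the spectrum of $h_{j-1}^s$ lies in $[0,3D^{j-1}]$, then that of $|h_{j-1}^s|^2$ lies in $[-D^j,D^j]$. This gives the assertion on the spectra, again by induction.

Given $x$, we choose $s_1,s_2,\dots$ successively so that $|h_j^s(x)-(-1)^j/8|\le\frac1{16}$. This is possible: we have $|h^s_{j-1}(x)|\le\frac3{16}$, so the value of $s_j$ which would give $h_j^s(x)=(-1)^j/8$ has modulus at most $\frac5{16}\big(1-\frac9{256}\big)^{-1}<\frac12$, and we take the nearest point of $\Sigma$. With this choice, the real part of $(-1)^j\Delta_j^s(x)$ is at least $\frac1{16}$ for each $j$.
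\end{proof}

\subsection{Zeros along an arc}

Equally spaced zeros with logarithmic gaps were already used in \cite{M1}. We show that, at an endpoint of the arc they occupy, their Blaschke product produces the signs in \eqref{eq good}. The link between imaginary powers and martingale transforms which underlies this computation is known from \cite{G}, and the transfer of martingales to rapidly growing frequencies from \cite{B}.

\begin{lem}\label{lem arc}
Let $x,y\in\T$ with $|x-y|\ge1$, and let $J$ be the closed arc running counterclockwise from $y$ to $x$. Let $|\alpha|=e^{-\eps}$, and let $\theta$ be the Blaschke product with $\theta(0)>0$ whose zeros are those $M$-th roots $a$ of $\alpha$ for which $a/|a|\in J$. If $K$ is larger than an absolute constant, then for all $s\in\Sigma^K$,
$$\Big|P(\bar\theta h^s)(x)-\sum_{j=1}^K(-1)^j\Delta_j^s(x)\Big|\le1.$$
\end{lem}
\begin{proof}
We compare $\theta$ with the outer function
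\begin{align*}
\Phi(z)&=\exp\Big(-\eps\int_J\frac{\zeta+z}{\zeta-z}\,dm(\zeta)\Big)\\
&=e^{-\eps m(J)}\exp\Big(\frac{i\eps}\pi\big(\log(1-\bar xz)-\log(1-\bar yz)\big)\Big).
\end{align*}
We have $|\Phi|\le1$ and $|\Phi'(z)|\le\eps(|x-z|^{-1}+|y-z|^{-1})$. With $\rho_j=1-D^{-j}$, this gives $\|\Phi'(\rho_j\,\cdot)\|_2\lesssim\eps D^{j/2}$. Moreover $\frac\eps\pi\log(1-\rho_j)=-j\pi$ and $\frac12\le|1-\rho_j\bar yx|\le2$, so $\Phi(\rho_jx)=(-1)^j+O(\eps)$. We apply Lemma~\ref{lem toeplitz}(ii) to each $\Delta_j^s$ and obtain
\begin{equation}\label{eq Phi}
P(\bar\Phi h^s)(x)=\sum_{j=1}^K(-1)^j\Delta_j^s(x)+O(K\eps).
\end{equation}

The $M$-th roots of $\alpha$ are the points $\rho\zeta_k$, where $\rho=e^{-\eps/M}$ and the $\zeta_k$ are equally spaced on $\T$. Let $|z|\le1-\frac1d$ and $u=\bar\zeta_kz$. The factor of $\theta$ attached to $\zeta_k\in J$ is
$$\frac{\rho-u}{1-\rho u}=1-(1-\rho)\frac{1+u}{1-\rho u}=\exp\Big(-\frac\eps M\cdot\frac{\zeta_k+z}{\zeta_k-z}+O\Big(\frac{d^2}{M^2}\Big)\Big).$$
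The function $\zeta\mapsto(\zeta+z)/(\zeta-z)$ and its derivative are $O(d^2)$ on $\T$. Its Riemann sum over the $\zeta_k\in J$ therefore differs from its integral over $J$ by $O(d^2/M)$. Hence $|\theta(z)-\Phi(z)|\lesssim d^2/M=1/d$. Since $\deg h^s\le3d$, Lemma~\ref{lem toeplitz}(i) gives
$$\big|P\big((\bar\theta-\bar\Phi)h^s\big)(x)\big|\lesssim d^{-1/2}.$$
This and \eqref{eq Phi} prove the lemma, because $K\eps+d^{-1/2}\to0$ as $K\to+\infty$.
\end{proof}

Recall that $\Pi_\theta h^s=h^s-\theta P(\bar\theta h^s)$. So in the situation of Lemma~\ref{lem arc} we have, for large $K$,
\begin{equation}\label{eq Pi}
|\Pi_\theta h^s(x)|\le K\ \text{ for all }s,\qquad|\Pi_\theta h^s(x)|\ge\frac K{16}-2\ \text{ if \eqref{eq good} holds}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop finite}}

We place all the polynomials $h^s$ in a single bounded function, on disjoint sets. This will also produce the second factor $K$.

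\smallskip
\emph{Step 1: the function and the zeros.} Enumerate $\Sigma^K\times\{1,-1\}$ as $(s(c),y_c)$, $1\le c\le Q$. Put
$$\alpha_c=e^{-\eps+2\pi ic/Q},\qquad\Theta_c=\prod_{c'<c}b_{\alpha_{c'}},\qquad I_c=\big\{e^{2\pi ic/Q+it}:\ |t|\le Q^{-2}\big\}.$$
The arcs $I_c$ are disjoint. On $\T$ we define
$$w_c(\zeta)=\mathbf 1_{I_c}(\zeta)\,\Theta_c(\zeta)\,\frac{1-\alpha_c\bar\zeta}{|1-\alpha_c\bar\zeta|}\,,\qquad f(\zeta)=\sum_{c=1}^Qh^{s(c)}(\zeta)\,w_c(\zeta^M).$$
Then $\|f\|_\infty\le1$. Consider the numbers
$$\Gamma_{c,c'}=P(\ov{\Theta_c}w_{c'})(\alpha_c)=\int\frac{\ov{\Theta_c(\zeta)}\,w_{c'}(\zeta)}{1-\alpha_c\bar\zeta}\,dm(\zeta).$$
By \eqref{eq param}, for large $K$,
\begin{equation}\label{eq diag}
\Gamma_{c,c}=\int_{I_c}\frac{dm(\zeta)}{|\zeta-\alpha_c|}\ge\frac1\pi\int_0^{Q^{-2}}\frac{dt}{\eps+t}\ge\frac1\pi\log\frac{Q\log2}{\pi^2}\gtrsim K.
\end{equation}
If $c'\ne c$ and $\zeta\in I_{c'}$, then $|\zeta-\alpha_c|\ge4/Q-Q^{-2}-\eps\ge1/Q$. The arcs have total measure less than $1/Q$, so
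\begin{equation}\label{eq offdiag}
\sum_{c'\ne c}|\Gamma_{c,c'}|\le1.
\end{equation}

We form a sequence $a_0,\dots,a_{QM-1}$ as follows: for $c=1,\dots,Q$ in turn, we list the $M$-th roots of $\alpha_c$ counterclockwise, starting from the direction $y_c$.

\smallskip
\emph{Step 2: the lower bound.} Let $x\in\T$. Choose $c$ such that $s(c)$ satisfies \eqref{eq good} and $|x-y_c|\ge1$. Let $\theta$ be the product of Lemma~\ref{lem arc} for $\alpha=\alpha_c$ and $y=y_c$. Put $l=(c-1)M$ and $n=l+\deg\theta$. Then $B_l(z)=\Theta_c(z^M)$, and $B_n/B_l$ is a unimodular multiple of $\theta$.

If $h$ is a polynomial of degree less than $M$ and $v\in L^2$, the Riesz projection of $h(\zeta)v(\zeta^M)$ is $h(z)(Pv)(z^M)$. Since $3d<M$, it follows that
$$f_l(z)=\sum_{c'}h^{s(c')}(z)\,P(\ov{\Theta_c}w_{c'})(z^M).$$
The zeros of $\theta$ are simple and satisfy $z^M=\alpha_c$. So $f_l-\sum_{c'}\Gamma_{c,c'}h^{s(c')}$ belongs to $\theta H^2$, on which $\Pi_\theta$ vanishes. From \eqref{eq block}, \eqref{eq Pi}, \eqref{eq diag} and \eqref{eq offdiag} we get
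\begin{equation}\label{eq K2}
|S_nf(x)-S_lf(x)|=\Big|\sum_{c'}\Gamma_{c,c'}\,\Pi_\theta h^{s(c')}(x)\Big|\ge\Gamma_{c,c}\Big(\frac K{16}-2\Big)-K\gtrsim K^2.
\end{equation}

\smallskip
\emph{Step 3: passage to a polynomial.} Let $R=M^{10}$, and let $\sigma f$ be the Fej\'er mean of $f$ with multipliers $(1-|j|/R)_+$. There are $QM\le M^2$ points $a_k$, and $1-|a_k|\ge M^{-2}$. Hence $\|\phi_k\|_\infty\le M^2$ and $\|\phi_k'\|_\infty\le3M^6$. Therefore
$$|\langle f-\sigma f,\phi_k\rangle|\le\|\phi_k-\sigma\phi_k\|_2\le\|\phi_k'\|_2/R\le3M^{-4},$$
and $|S_n(f-\sigma f)|\le3$ for $n\le QM$. So \eqref{eq K2} still gives a lower bound of order $K^2$ when $f$ is replaced by $\sigma f$.

Let $G(\zeta)=\zeta^R\sigma f(\zeta)$. It is a polynomial of degree at most $2R$, and $\|G\|_\infty\le1$. Put $N_K=2R+1+QM$ and let $N_K\le N<N_{K+1}$. The final sequence consists of $R$ terms equal to $0$, then the $QM$ points above, then terms equal to $0$ until its length is $N$. Its Blaschke product is divisible by $z^{2R+1}$, so $S_NG=G$. For $k<QM$, its MT function of index $R+k$ is $z^R\phi_k$. Consequently, in the new system, $|S_{R+n}G(x)-S_{R+l}G(x)|\gtrsim K^2$.

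Finally $N_K\le4\cdot2^{30KQ^3}$, so $\log\log N\le\log\log N_{K+1}\lesssim K$. The proposition follows. \qed

\subsection{Divergent series}

All our examples are obtained by concatenation. Let $(N_j)_{j\ge1}$ be large integers, let $(l_j)_{j\ge1}$ be nonnegative integers with $l_{j+1}\ge l_j+N_j$, and let $t_j>0$ with $\sum t_j\le1$. We put the points given by Prop.~\ref{prop finite} for $N=N_j$ at the positions $l_j,\dots,l_j+N_j-1$, and we set $a_n=0$ at all other positions. Infinitely many $a_n$ vanish, so the system is complete. If $G_j$ denotes the corresponding polynomial, we define
$$f=\sum_{j\ge1}t_jB_{l_j}G_j\in A(\D).$$
The condition $S_NG=G$ of Prop.~\ref{prop finite} shows that $B_{l_j}G_j$ is a linear combination of the $\phi_n$ with $l_j\le n<l_j+N_j$. Hence, for all $j$ and all $x\in\T$,
\begin{equation}\label{eq glue}
|S_{l_j}f(x)|\le1,\qquad\max_{l_j\le n\le l_j+N_j}|S_nf(x)-S_{l_j}f(x)|\ge c_0t_j(\log\log N_j)^2.
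\end{equation}

\begin{thm}\label{thm div}
Let $(u_n)$ be a positive sequence with $u_n=o((\log\log n)^2)$. There are a complete MT system and $f\in A(\D)$ such that
$$\limsup_{n\to+\infty}\frac{|S_nf(x)|}{u_n}=+\infty\qquad\text{for every }x\in\T.$$
In particular, the MT series of a function in $A(\D)$ can diverge unboundedly at every point of $\T$.
\end{thm}
\begin{proof}
Take $t_j=2^{-j}$, $l_1=0$ and $l_{j+1}=l_j+N_j$. We have $\max_{n\le N}u_n=o((\log\log N)^2)$. So once $l_j$ is known, we can choose $N_j$ such that
$$c_02^{-j}(\log\log N_j)^2\ge1+j\max_{n\le l_j+N_j}u_n.$$
By \eqref{eq glue}, for every $x$ and every $j$ there is $n\ge l_j$ with $|S_nf(x)|\ge ju_n$.
\end{proof}

\begin{exa}\label{ex modulus}
There are a complete MT system and $f\in A(\D)$, with $\omega_f(\delta)=O((\log\log\frac1\delta)^{-2})$ as $\delta\to0$, such that $(S_nf(x))_n$ diverges for every $x\in\T$.
\end{exa}
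\begin{proof}
Take $l_1=0$, $l_{j+1}=l_j+N_j$ and $t_j=(\log\log N_j)^{-2}$. We choose the $N_j$ successively so that $N_j\ge\|B_{l_j}'\|_\infty$, $t_1\le\frac12$ and $t_{j+1}\le t_j/2$. By \eqref{eq glue}, the Cauchy criterion fails at every point.

Bernstein's inequality gives $\|(B_{l_j}G_j)'\|_\infty\le2N_j$. So for small $\delta$,
$$\omega_f(\delta)\le\sum_{N_j\le\delta^{-1/2}}2t_jN_j\delta+\sum_{N_j>\delta^{-1/2}}2t_j\le2\delta^{1/2}+4\big(\log\log\delta^{-1/2}\big)^{-2}.\qedhere$$
\end{proof}

\begin{cor}\label{cor alpha}
For $\alpha>0$, the two conditions below are equivalent.
\begin{enumerate}[(i)]
\item For every complete MT system and every $f\in A(\D)$ with $\omega_f(\delta)=O((\log\log\frac1\delta)^{-\alpha})$, we have $S_nf\to f$ almost everywhere.
\item $\alpha>2$.
\end{enumerate}
\end{cor}
\begin{proof}
If $\alpha>2$, then \eqref{eq dini} holds and Th.~\ref{thm test} applies. If $\alpha\le2$, Example~\ref{ex modulus} contradicts (i).
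\end{proof}

We do not know whether \eqref{eq dini} is the exact condition for moduli of continuity outside this scale.

Our last example shows that the hypothesis $\sup_n|a_n|<1$ in the convergence theorem of \cite{M1} cannot be replaced by any bound on $|a_n|$ that tends to $1$.

\begin{exa}
Let $r_n\in[0,1)$ with $r_n\to1$. There are a complete MT system with $|a_n|\le r_n$ for all $n$, and $f\in A(\D)$, such that $\sup_n|S_nf(x)|=+\infty$ for every $x\in\T$.
\end{exa}
\begin{proof}
Take $t_j=2^{-j}$ and $N_j$ with $\log\log N_j\ge2^j$. Then choose the $l_j$ successively, so large that for $n\ge l_j$ the number $r_n$ exceeds the moduli of the $N_j$ points of the $j$-th block. The conclusion follows from \eqref{eq glue}.
\end{proof}

\end{document}
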